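\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\operatorname{Rc}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\div}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Isoperimetric foliations and the Yamabe problem]{Isoperimetric foliations of Poincar\'e--Einstein manifolds and strictly pseudoconvex domains}
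\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Which regions of a Riemannian manifold have the least boundary area for their volume? Away from spaces with many symmetries, one can hope for an answer only when the volume is very small or very large. M. Eichmair and J. Metzger \cite{EM} have found the answer for large volumes in manifolds that are asymptotic to Schwarzschild. There, a positive mass forces the isoperimetric surfaces to be the leaves of a single foliation.

In this paper we describe the large isoperimetric regions in two classical families of manifolds whose boundary at infinity need not have any symmetry: Poincar\'e--Einstein manifolds, and strictly pseudoconvex domains with their canonical metrics. We show that these regions are determined by the Yamabe problem on the boundary at infinity.

In both families, the complement of a bounded set is a product $[r_0,\infty)\times N$, where $N$ carries a conformal structure or a CR structure. We write $Y$ for the Yamabe constant of this structure. Normalizations and the remaining terminology are fixed in Section \ref{sec:definitions} and in the appendices.

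\begin{theorem}\label{thm:main}
Let $(M,g)$ be one of the following:
\begin{enumerate}[(a)]
\item a Poincar\'e--Einstein manifold of dimension $n+1\geq 4$ other than hyperbolic space, in which case we let $Q=n$;
\item a smoothly bounded strictly pseudoconvex domain in $\C^m$, $m\geq 2$, that is not biholomorphic to the ball, with its complete K\"ahler--Einstein metric or its Bergman metric, in which case we let $Q=2m$.
\end{enumerate}
There is $V_0>0$ such that $(M,g)$ contains isoperimetric regions of every volume $V\geq V_0$. Each of them is the region enclosed by a smooth graph $\{r=\rho(y)\}$ over $N$, of area
\begin{equation}\label{eq:expansion}
A_g(V)=QV+\frac{Y+o(1)}{Q-2}\,(QV)^{\frac{Q-2}{Q}}\qquad\text{as }V\to\infty .
\end{equation}
Every sequence of isoperimetric regions with volumes $V_i\to\infty$ has a subsequence along which
\begin{equation}\label{eq:convergence}
\rho_i-\frac1Q\log(QV_i)\to\frac{2}{Q-2}\log u\qquad\text{uniformly on }N,
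\end{equation}
where $u$ is a Yamabe minimizer. If the Yamabe minimizer is unique and non-degenerate, then, for $V_0$ large enough, there is exactly one isoperimetric region $\Omega_V$ of each volume $V\geq V_0$. The hypersurfaces $\partial\Omega_V$ are then strictly volume preserving stable and form a smooth foliation of $M\setminus\Omega_{V_0}$.
\end{theorem}

In case (a), the isoperimetric surfaces, rescaled to unit area, thus subconverge to Yamabe metrics of the conformal infinity. The hypothesis in the last part of the theorem holds whenever $Y\leq 0$. In case (a) it also holds when the conformal infinity contains an Einstein metric. Some hypothesis is needed, since uniqueness fails already for certain quotients $\Hyp^{n+1}/\mathbb{Z}$; see Remark \ref{rem:examples}.

We prove Theorem \ref{thm:main} for a larger class of manifolds, defined by asymptotic conditions alone, in Corollary \ref{cor:expansion} and Theorems \ref{thm:graphs} and \ref{thm:foliation}. Propositions \ref{prop:PE} and \ref{prop:domains} verify the hypotheses of these results in cases (a) and (b).

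The study of large isoperimetric regions in asymptotically flat manifolds goes back to G. Huisken and S.-T. Yau \cite{HY} and to H. Bray \cite{Bray}; see \cite{EM,CESY}, and \cite{CEV} for conical ends. In negative curvature, O. Chodosh \cite{Chodosh} and O. Chodosh, M. Eichmair, Y. Shi, and J. Zhu \cite{CESZ} have treated three-manifolds that are asymptotic to Schwarzschild--anti-de Sitter. F. Vargas Pallete and C. Viana \cite{VV} have treated convex co-compact hyperbolic three-manifolds. In the two model spaces excluded from Theorem \ref{thm:main}, the isoperimetric regions are geodesic balls. This is classical for hyperbolic space, and it is part of a recent preprint of D. Kalaj \cite{Kalaj} for complex hyperbolic space.

The link with the Yamabe problem has two antecedents. N. Seiberg and E. Witten \cite{SW} and E. Witten and S.-T. Yau \cite{WY} observed that, for a graph of fixed shape that moves to infinity in a Poincar\'e--Einstein manifold, the leading term of area minus $n$ times volume is the energy of the conformal Laplacian. R. Mazzeo and F. Pacard \cite{MP} used perturbation methods to construct constant mean curvature foliations from metrics of constant scalar curvature at infinity. Theorem \ref{thm:main} goes beyond these results in the following respects:
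\begin{enumerate}[(i)]
\item The comparison is global. Competitors are arbitrary sets of finite perimeter. They may have many sheets or holes, and they may lose volume to infinity at any number of scales.
\item The conformal infinity is arbitrary. Its topology and the sign of $Y$ are not restricted, and no non-degeneracy is assumed for existence, regularity, or convergence. In particular, large isoperimetric surfaces are smooth in every dimension.
\item The result covers complex hyperbolic ends, where the limiting problem is only subelliptic. We know of no earlier description of the large isoperimetric regions of a general strictly pseudoconvex domain.
\end{enumerate}

The key step is an effective comparison of area and volume, given in Section \ref{sec:comparison}. The area functional has linear growth, and so it does not control the Dirichlet energy of a height function. We show that in every slab of the end, an arbitrary set can nevertheless be replaced by a function of finite Dirichlet energy, with the sharp constant and with a subcritical error. The same estimate excludes both the loss of volume to infinity and the formation of thin spikes.

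Our second main result concerns regions of \emph{every} volume. Let $A_{\Hyp}$ be the isoperimetric area function of $\Hyp^{n+1}$, and let $Y(\Sph^n)$ be the Yamabe constant of the round sphere.

\begin{theorem}\label{thm:sharp}
Let $(M,g)$ be a Poincar\'e--Einstein manifold of dimension $n+1\geq4$ with $Y>0$, and let $\theta=(Y/Y(\Sph^n))^{n/2}$. Then
\begin{equation}\label{eq:sharp}
A_g(V)\geq\theta\,A_{\Hyp}(V/\theta)\qquad\text{for all }V>0 .
\end{equation}
For every such manifold, $\theta$ is the largest constant with this property. If $n=3$, the renormalized volume of $(M,g)$ is at most $\frac{4\pi^2}{3}\theta$.
\end{theorem}

Theorem \ref{thm:sharp} is a counterpart in negative curvature of S. Brendle's inequality \cite{Brendle}, with $\theta$ in place of the asymptotic volume ratio. It implies the lower bound for the volume of geodesic balls due to G. Li, J. Qing, and Y. Shi \cite{LQS}; see also \cite{DJ}. Related results on Cheeger constants and on Yamabe invariants of compactifications are in \cite{HMR,WW}. The proof is given in Section \ref{sec:sharp}. It carries \eqref{eq:expansion} back from infinity by means of a monotone quantity, in the manner of \cite{BP,Bray} and of the proof of Brendle's inequality by G. Antonelli, E. Pasqualetto, M. Pozzetta, and D. Semola \cite{APPS2}.

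\section{Definitions and Notation}\label{sec:definitions}

Let $(N,\gamma)$ be a closed Riemannian manifold with an orthogonal splitting $TN=\CH\oplus\CT$ such that $\CH+[\CH,\CH]=TN$. In our applications, either $\CT=0$ or $\CH$ is a contact distribution. We assume that $Q:=\operatorname{rank}\CH+2\operatorname{rank}\CT\geq3$ and let
\[
q:=\frac{Q-2}{2},\qquad p:=\frac{2Q}{Q-2},\qquad g_0:=dr^2+e^{2r}\gamma|_\CH+e^{4r}\gamma|_\CT .
\]
Note that $pq=Q$. If $\mu$ is the volume measure of $\gamma$, then that of $g_0$ is $e^{Qr}dr\,d\mu$.

A function on $[r_0,\infty)\times N$ is said to be $O(e^{-ar})$ if it, and each of its iterated derivatives along $\partial_r$ and along vector fields on $N$, is bounded by a multiple of $e^{-ar}$. For tensors, this notation refers to the components in the $g_0$-orthonormal frames $\partial_r$, $e^{-r}Z_j$, $e^{-2r}T_k$, where $Z_j$ and $T_k$ are local orthonormal frames of $\CH$ and $\CT$.

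\begin{definition}\label{def:admissible}
A connected complete Riemannian manifold $(M,g)$ is admissible if the complement of a bounded open set is identified with $[r_0,\infty)\times N$ so that
\[
g=g_0+O(e^{-r})\qquad\text{and}\qquad H=Q+Se^{-2r}+O(e^{-3r}).
\]
Here, $H$ is the mean curvature with respect to $g$ of the slices $N_r=\{r\}\times N$, and $S\in C^\infty(N)$.
\end{definition}

We extend $r$ smoothly to $M$, with $r<r_0$ outside of the end, and let $M_t:=\{r<t\}$. We fix a smooth vector field $X$ with $|X|\leq1$ that equals the outward unit normal of the slices in the end. Thus $\div X=H$ there.

For a set $\Omega\subset M$ of finite perimeter, we write $|\Omega|$ for its volume, $\partial^*\Omega$ for its reduced boundary, $\nu$ for its outward normal, and $P(\Omega)$ for its perimeter. We identify sets that differ by a null set. Let
\[
A_g(V):=\inf\{P(\Omega):|\Omega|=V\},\qquad D(\Omega):=P(\Omega)-Q|\Omega|,
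\]
and $R(V):=\frac1Q\log(QV)$. A set with $P(\Omega)=A_g(|\Omega|)$ is an isoperimetric region.

Admissible manifolds have bounded geometry. Indeed, given $y\in N$ and $R$ large, choose coordinates $(x,z)$ centered at $y$ with $\CH_y=\{dz=0\}$. In the \emph{unit charts} $(r-R,e^Rx,e^{2R}z)$, the metric $g$ is uniformly positive and bounded in every $C^k$ on bounded sets.

Let $\nabla_\CH$ be the component in $\CH$ of the gradient, and let $\Delta_\CH=\div_\mu\nabla_\CH$. Let $W^{1,2}$ be the space of functions $u\in L^2(N)$ with $\nabla_\CH u\in L^2$. Integrals and norms on $N$ are taken with respect to $\mu$. We use the following classical facts \cite{RS,NSW,SC}.
\begin{enumerate}[(F1)]
\item $W^{1,2}$ embeds continuously into $L^p$ and compactly into $L^2$.
\item Small balls of radius $s$ for the Carnot--Carath\'eodory distance $d$ have measure comparable to $s^Q$. On each component of $N$, the Green's function of $\Delta_\CH$ satisfies $|\nabla_\CH G(x,\cdot)|\leq Cd(x,\cdot)^{1-Q}$.
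\end{enumerate}

\begin{definition}
The Yamabe energy and the Yamabe constant of an admissible manifold are
\[
\CE(u):=\int_N\tfrac1q|\nabla_\CH u|^2+Su^2\qquad\text{and}\qquad Y:=\inf\{\CE(u):\|u\|_p=1\}.
\]
A Yamabe minimizer is a function $u\geq0$ that achieves this infimum. We let $Y_*\in(0,\infty)$ be the supremum of the numbers $A$ for which there is $C$ with
\begin{equation}\label{eq:aubin}
A\|v\|_p^2\leq\tfrac1q\|\nabla_\CH v\|_2^2+C\|v\|_2^2\qquad\text{for all }v\in W^{1,2}.
\end{equation}
Clearly $Y\leq Y_*$. We say that $(M,g)$ is subcritical if $N$ is connected and $Y<Y_*$, or if every component of $N$ has negative Yamabe constant.
\end{definition}

By the standard regularity theory \cite{LP,JL1,RS}, a Yamabe minimizer is smooth, and on each component of $N$ it is either positive or zero. It cannot vanish on a component with negative Yamabe constant. For if $v$ is supported there and $\CE(v)<0$, then adding $tv$ lowers the energy at order $t^2$ and changes the norm only at order $t^p$. Thus Yamabe minimizers are positive in the subcritical case.

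The function $r$ is not unique. Changing it amounts to a conformal change at infinity.

\begin{lemma}[Cf. \cite{WY,MP}]\label{lem:gauge}
Let $u\in C^\infty(N)$ be positive. Then $(M,g)$ is also admissible in the coordinates $(r',y)$, where $r'=r-\frac1q\log u(y)$, with
\[
\gamma'=u^{2/q}\gamma|_\CH+u^{4/q}\gamma|_\CT,\qquad\mu'=u^p\mu,\qquad S'=u^{1-p}\big(-\tfrac1q\Delta_\CH u+Su\big).
\]
We have $\CE'(v)=\CE(uv)$, and the constants $Y$ and $Y_*$ are unchanged.
\end{lemma}

\begin{proof}
Let $f=\frac1q\log u$. Since $df=O(e^{-r})$, we have $g=g_0'+O(e^{-r})$. Let $Z$ be the gradient of $f$ along the slices $N_r$ with respect to $g$. The unit normal of the level sets of $r'$ is
\[
X'=X-Z-\tfrac12|Z|^2X+O(e^{-3r}).
\]
The vector field $Z-e^{-2r}\nabla_\CH f$ is tangent to the slices, and its components in a fixed frame on $N$ are $O(e^{-3r})$. Hence $\div Z=e^{-2r}\Delta_\CH f+O(e^{-3r})$ and $|Z|^2=e^{-2r}|\nabla_\CH f|^2+O(e^{-3r})$. It follows that
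\[
\div X'=Q+e^{-2r}\big(S-\Delta_\CH f-q|\nabla_\CH f|^2\big)+O(e^{-3r}).
\]
This is the formula for $S'$. An integration by parts gives $\CE'(v)=\CE(uv)$, and the last assertion follows.
\end{proof}

If $u$ is a positive Yamabe minimizer, we call $(r',y)$ the \emph{coordinates adapted to $u$}. In these coordinates, $\mu(N)=1$ and $S=Y$. We say that $u$ is \emph{non-degenerate} if, in these coordinates,
\begin{equation}\label{eq:nondegenerate}
\int_N|\nabla_\CH\phi|^2-2Y\phi^2>0\qquad\text{for all }\phi\in W^{1,2}\setminus\{0\}\text{ with }\int_N\phi=0 .
\end{equation}
This means that the second variation of the Yamabe quotient is positive.

\section{An effective comparison of area and volume}\label{sec:comparison}

Let $(M,g)$ be admissible, and let $\Omega\subset M$ have finite volume and finite perimeter. Since $X$ and $\div X$ are bounded, the divergence theorem gives
\begin{equation}\label{eq:calibration}
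D(\Omega)=\int_{\partial^*\Omega}\big(1-g(X,\nu)\big)+\int_\Omega(\div X-Q).
\end{equation}
For an open interval $I\subset(r_0,\infty)$ we let
\[
E(\Omega,I):=\int_{\partial^*\Omega\cap(I\times N)}\big(1-g(X,\nu)\big),\qquad\vol(\Omega,I):=|\Omega\cap(I\times N)| .
\]

\begin{lemma}\label{lem:model}
If $I\subset(t,\infty)$ and $t$ is large, then $E(\Omega,I)$ and $\vol(\Omega,I)$ change by factors between $1-Ce^{-t}$ and $1+Ce^{-t}$ when $(g,X)$ is replaced by $(g_0,\partial_r)$.
\end{lemma}

\begin{proof}
This is clear for the volume element. Let $\omega$ be a covector. Let $a=\omega(X)$, and let $b$ be the length of the restriction of $\omega$ to the slice. Up to the volume element, the integrand of $E$ at the conormal $\omega$ is $\Phi(a,b)=\sqrt{a^2+b^2}-a$. Passing to $(g_0,\partial_r)$ changes $b$ by at most $Ce^{-t}b$, and $a$ by at most $Ce^{-t}\sqrt{a^2+b^2}$. If $b>0$, the claim follows because $|\partial_a\log\Phi|=(a^2+b^2)^{-1/2}$ and $|b\,\partial_b\log\Phi|\leq2$. The case $b=0$ follows by continuity.
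\end{proof}

Given $I=(t,t+L)$, we define a function $w:N\to[e^{qt},e^{q(t+L)}]$ by
\begin{equation}\label{eq:w}
w(y):=e^{qt}+\int_I\chi_\Omega(r,y)\,qe^{qr}\,dr .
\end{equation}
In general, $w$ is only of bounded variation.

\begin{proposition}\label{prop:approximation}
Given $\eta\in(0,1]$ and $L_0>0$, there are $t_0,C>0$ with the following property. Let $t\geq t_0$, $L\leq L_0$, $I=(t,t+L)$, and $E=E(\Omega,I)$. There are a measurable set $K\subset N$ and a function $v\in W^{1,2}$ with values in $[e^{qt},e^{q(t+L)}]$ such that $\Omega$ agrees with $\{e^{qr}<w\}$ in $I\times(N\setminus K)$, and
\[
e^{Qt}\mu(K)\leq CE,\qquad\frac1q\int_N|\nabla_\CH v|^2\leq(1+\eta)\,2qE,\qquad\int_N|v-w|^p\leq CE^{\frac{Q}{Q-1}} .
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:model}, we may compute with $g_0$. Let $\Sigma=\partial^*\Omega\cap(I\times N)$ and $\nu_r=g_0(\nu,\partial_r)$. The projection $\pi:\Sigma\to N$ has Jacobian $e^{-Qr}|\nu_r|$. Let
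\[
B_0:=\{x\in\Sigma:\nu_r<(1+\eta)^{-1}\},\qquad K:=\pi(B_0),\qquad B:=\pi^{-1}(K).
\]
The area of $B_0$ is at most $CE$, and hence $e^{Qt}\mu(K)\leq CE$.

We use the slicing theory for sets of finite perimeter \cite[Section 3.11]{AFP}. For almost every $y$, the set $\{r\in I:(r,y)\in\Omega\}$ is a finite union of intervals. Their endpoints in $I$ are the points of $\pi^{-1}(y)$, with $\nu_r<0$ at left endpoints and $\nu_r>0$ at right endpoints. If $y\notin K$, there is no left endpoint in $I$. The slice is then $\{r\in I:e^{qr}<w(y)\}$, and $\pi^{-1}(y)$ has at most one point. If $y\in K$, then, since left and right endpoints alternate, $\pi^{-1}(y)$ has at most three times as many points as $\pi^{-1}(y)\cap B_0$. As $\nu_r\geq\frac12$ outside of $B_0$, the area formula shows that the area of $B$ is at most $CE$.

Let $Z$ be a smooth section of $\CH$. By the divergence theorem,
\[
\int_Nw\,\div_\mu Z=\int_\Sigma qe^{(q-Q)r}g_0(Z,\nu),\qquad\text{where}\quad|g_0(Z,\nu)|\leq e^r|Z|_\gamma\sqrt{1-\nu_r^2}.
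\]
We split the integral on the right into its parts over $\Sigma\setminus B$ and over $B$. This decomposes the distribution $\nabla_\CH w$ as $a+b$, where $b$ is a vector valued measure of total mass
\[
\|b\|\leq Ce^{(q+1-Q)t}E .
\]
Since $\pi$ is one-to-one on $\Sigma\setminus B$ up to a null set, $a$ is a function. It vanishes outside of $\pi(\Sigma\setminus B)$, and $|a|\circ\pi\leq qe^{(q+1)r}\nu_r^{-1}\sqrt{1-\nu_r^2}$. Using $2q+2=Q$, we obtain
\[
\int_N|a|^2\leq q^2\int_{\Sigma\setminus B}\frac{1-\nu_r^2}{\nu_r}\leq2q^2(1+\eta)E .
\]

Let $v_0\in W^{1,2}$ minimize $\|\nabla_\CH v_0-a\|_2$ and have the same mean as $w$ on each component of $N$. Then $\|\nabla_\CH v_0\|_2\leq\|a\|_2$ and $\Delta_\CH(w-v_0)=\div_\mu b$. By (F2),
\[
|w-v_0|(x)\leq C\int_Nd(x,y)^{1-Q}\,d|b|(y).
\]
The functions $d(\cdot,y)^{1-Q}$ are uniformly bounded in weak $L^{Q/(Q-1)}$, which is a normable space. Hence
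\[
\mu(\{|w-v_0|>s\})\leq C(\|b\|/s)^{\frac{Q}{Q-1}}\qquad\text{for all }s>0 .
\]
Let $v$ be the truncation of $v_0$ to $[e^{qt},e^{q(t+L)}]$. Then $|w-v|\leq\min\{|w-v_0|,Ce^{qt}\}$. Since $p>\frac{Q}{Q-1}$, integrating the last estimate gives
\[
\int_N|w-v|^p\leq Ce^{pqt}\big(e^{-qt}\|b\|\big)^{\frac Q{Q-1}}\leq CE^{\frac{Q}{Q-1}}.\qedhere
\]
\end{proof}

The exponent $\frac{Q}{Q-1}$ of the error is smaller than the exponent $\frac p2=\frac Q{Q-2}$ of the Sobolev inequality. This is why the sharp constant survives in part (b) of the next result. We let $\Psi(s):=s+s^{p/2}$.

\begin{theorem}[Effective comparison]\label{thm:comparison}
Let $\Omega$ have finite volume and finite perimeter, and let $\Omega^c=M\setminus\Omega$. The following estimates hold, with constants that do not depend on $\Omega$.
\begin{enumerate}[(a)]
\item Let $t$ be large, $0<\delta<L\leq3$, and $I=(t,t+L)$. Then
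\begin{align*}
\vol(\Omega,(t+\delta,t+L))&\leq C\delta^{-p}\,\Psi\big(E(\Omega,I)+e^{-2t}\vol(\Omega,I)\big),\\
\vol(\Omega^c,(t,t+L-\delta))&\leq C\delta^{-p}\,\Psi\big(E(\Omega,I)+e^{-2t}\vol(\Omega^c,I)\big).
\end{align*}
\item Given $\eta>0$, there are $L,C,t_0>0$ such that for $t\geq t_0$ and $I=(t,\infty)$,
\[
Q\vol(\Omega,(t+L,\infty))\leq(1+\eta)\Big(\frac{2qE(\Omega,I)+Ce^{-2t}\vol(\Omega,I)}{Y_*}\Big)^{\frac p2}+CE(\Omega,I).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
We again compute with $g_0$. Let $I=(t,t+L)$, and let $w,v,K,E$ be as in Proposition \ref{prop:approximation}. Let $c\in\R$. We apply \eqref{eq:aubin} to $v-c$ with $A$ close to $Y_*$, and use the triangle inequality to pass from $v$ to $w$. We absorb the error by means of $E^{Q/(Q-1)}\leq\eta E^{p/2}+C_\eta E$. After renaming $\eta$, this gives
\begin{equation}\label{eq:sobolevw}
\int_N|w-c|^p\leq(1+\eta)\Big(\frac{2qE+C\|w-c\|_2^2}{Y_*}\Big)^{\frac p2}+CE,
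\end{equation}
where $C$ depends on $\eta$ and on an upper bound for $L$. By \eqref{eq:w},
\begin{equation}\label{eq:L2}
\|w-e^{qt}\|_2^2\leq Ce^{-2t}\vol(\Omega,I),\qquad\|w-e^{q(t+L)}\|_2^2\leq Ce^{-2t}\vol(\Omega^c,I).
\end{equation}
Moreover, the volume of $I\times K$ is at most $CE$.

If $y\notin K$ and the slice of $\Omega$ over $y$ meets $(t+\delta,t+L)$, then $w(y)-e^{qt}\geq q\delta e^{qt}$. Hence
\[
\vol(\Omega,(t+\delta,t+L))\leq C\delta^{-p}\int_N|w-e^{qt}|^p+CE .
\]
The first estimate in (a) now follows from \eqref{eq:sobolevw} and \eqref{eq:L2}. The second follows in the same way with $c=e^{q(t+L)}$.

For (b), let $k$ be a large integer and $L=k^2$. Consider the function $w$ associated with an interval $(s,s+L)$. If $y\notin K$ and the slice of $\Omega$ over $y$ meets $(s+k,s+L)$, then $w(y)-e^{qs}\geq(1-e^{-qk})w(y)$. Hence
\[
Q\vol(\Omega,(s+k,s+L))\leq(1-e^{-qk})^{-p}\int_N|w-e^{qs}|^p+CE(\Omega,(s,s+L)).
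\]
Fix $j\in\{0,\ldots,k-1\}$. We insert \eqref{eq:sobolevw} and \eqref{eq:L2} and sum over $s=t+jk+lL$ with $l=0,1,\ldots$. The intervals $(s,s+L)$ are disjoint, and $x\mapsto x^{p/2}$ is superadditive. The sum is therefore bounded by $(1-e^{-qk})^{-p}$ times the right hand side of (b). Almost every height above $t+L$ is omitted from the sum for exactly one value of $j$. Averaging over $j$, we obtain the same bound for $(1-\frac1k)Q\vol(\Omega,(t+L,\infty))$. We take $k$ large and rename $\eta$.
\end{proof}

\section{The isoperimetric area function at large volumes}\label{sec:profile}

The following result is a concentration-compactness principle, in the sense of P.-L. Lions \cite{Lions}, for subsets of $M$. The number $\beta$ is the fraction of the volume that escapes to infinity.

\begin{theorem}\label{thm:compactness}
Let $(M,g)$ be admissible. Let $\Omega_i\subset M$ satisfy $|\Omega_i|\to\infty$ and $D(\Omega_i)\leq Ce^{2qR_i}$, where $R_i=R(|\Omega_i|)$. There are a subsequence and a function $u\in W^{1,2}$ with $u\geq0$ and $\beta:=1-\int_Nu^p\geq0$ such that the translated sets $\{(s,y):(R_i+s,y)\in\Omega_i\}$ converge to $\{e^{qs}<u(y)\}$ locally in measure on $\R\times N$, and
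\begin{equation}\label{eq:liminf}
\liminf_{i\to\infty}\,2q\,e^{-2qR_i}D(\Omega_i)\geq\CE(u)+Y_*\beta^{2/p}.
\end{equation}
\end{theorem}

\begin{proof}
We have $|\div X-Q|\leq Ce^{-2r}$ on $M$. For fixed $L\geq0$ and large $i$,
\begin{equation}\label{eq:tails}
\int_{\Omega_i\cap M_{R_i-L}}e^{-2r}\leq Ce^{-2qL}e^{2qR_i},\qquad\int_{\Omega_i\setminus M_{R_i+L}}e^{-2r}\leq e^{-2L}e^{2qR_i}.
\end{equation}
Taking $L=0$ and using \eqref{eq:calibration}, we see that $E(\Omega_i,(r_0,\infty))\leq Ce^{2qR_i}$.

We apply Proposition \ref{prop:approximation} on $(R_i-L,R_i+L)$. Then $\mu(K_i)\to0$ and
\[
e^{-qR_i}\|v_i-w_i\|_p\leq Ce^{-qR_i/(Q-1)}\to0 .
\]
The functions $e^{-qR_i}v_i$ are bounded in $W^{1,2}$. Along a subsequence they converge in $L^2$ to a function $u_L$, and the translated sets converge to $\{e^{qs}<u_L\}$ in $(-L,L)\times N$. The limit does not depend on $\eta$, because $w_i$ does not. Thus
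\begin{equation}\label{eq:middle}
\frac1q\int_N|\nabla_\CH u_L|^2\leq\liminf_{i\to\infty}\,2q\,e^{-2qR_i}E(\Omega_i,(R_i-L,R_i+L)).
\end{equation}
By a diagonal argument, there is $u:N\to[0,\infty]$ whose truncation to $[e^{-qL},e^{qL}]$ is $u_L$ for every positive integer $L$. Since $|M_{R_i-L}|\leq Ce^{Q(R_i-L)}$, we have for each $L$ that
\begin{equation}\label{eq:escape}
\lim_{i\to\infty}Qe^{-QR_i}\vol(\Omega_i,(R_i+L,\infty))=1-\int_N\min\{u,e^{qL}\}^p .
\end{equation}
In particular, $\int_Nu^p\leq1$, and the limit in \eqref{eq:escape} is at least $\beta$. By \eqref{eq:middle}, $u\in W^{1,2}$. From the expansion of $H$ and \eqref{eq:tails} we obtain
\begin{equation}\label{eq:potential}
\lim_{i\to\infty}\,2q\,e^{-2qR_i}\int_{\Omega_i}(\div X-Q)=\int_NSu^2 .
\end{equation}
Finally, we apply Theorem \ref{thm:comparison} (b) with $t=R_i+L$ and divide by $e^{QR_i}$. The term that is linear in $E$ tends to zero. In view of \eqref{eq:escape},
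\begin{equation}\label{eq:top}
(1+\eta)^{-2/p}\,Y_*\beta^{2/p}\leq\liminf_{i\to\infty}\,2q\,e^{-2qR_i}E(\Omega_i,(R_i+L,\infty))+C_\eta e^{-2L}.
\end{equation}
We insert \eqref{eq:middle}, \eqref{eq:potential}, and \eqref{eq:top} into \eqref{eq:calibration}. Letting first $L\to\infty$ and then $\eta\to0$ gives \eqref{eq:liminf}.
\end{proof}

\begin{corollary}\label{cor:expansion}
The expansion \eqref{eq:expansion} holds in every admissible manifold. If $(M,g)$ is subcritical and $2q\,e^{-2qR_i}D(\Omega_i)\to Y$ in Theorem \ref{thm:compactness}, then $u$ is a Yamabe minimizer. In the coordinates adapted to $u$, we then have $|\Omega_i\,\triangle\,M_{R_i}|=o(|\Omega_i|)$.
\end{corollary}

\begin{proof}
Let $u$ be smooth and positive with $\|u\|_p=1$. We use the coordinates of Lemma \ref{lem:gauge}, in which $\mu'(N)=1$ and $\int_NS'd\mu'=\CE(u)$. By \eqref{eq:calibration},
\begin{equation}\label{eq:competitor}
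Q\,|\{r'<t\}|=(1+o(1))e^{Qt},\qquad2q\,D(\{r'<t\})=(\CE(u)+o(1))e^{2qt}
\end{equation}
as $t\to\infty$. Since $\CE(u)$ can be taken arbitrarily close to $Y$, this gives the upper bound in \eqref{eq:expansion}.

For the lower bound, note that the right hand side of \eqref{eq:liminf} is at least
\[
Y(1-\beta)^{2/p}+Y_*\beta^{2/p}\geq Y+\big(Y_*-\max\{Y,0\}\big)\beta^{2/p}\geq Y .
\]
In the subcritical case, equality forces $\beta=0$ and $\CE(u)=Y$. The last assertion then follows from the local convergence and \eqref{eq:escape}.
\end{proof}

\section{Large isoperimetric regions are graphs}\label{sec:graphs}

\begin{theorem}\label{thm:graphs}
Let $(M,g)$ be admissible and subcritical. There is $V_0>0$ such that isoperimetric regions of every volume $V\geq V_0$ exist, and such that each of them is the region enclosed by a smooth graph $\{r=\rho(y)\}$. As $V\to\infty$, we have $|d\rho|_{g_0}\to0$ uniformly along these graphs, and their mean curvature is $Q+(Y+o(1))(QV)^{-2/Q}$. Every sequence of such regions with $V_i\to\infty$ has a subsequence that satisfies \eqref{eq:convergence} for a Yamabe minimizer $u$.
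\end{theorem}

We replace the volume constraint by a penalty. Let $\Lambda=2|Y|+1$. Given $V$ large, let $R=R(V)$ and $\varepsilon=e^{-R}$. For $T\in[2R,\infty]$, we consider the problem of minimizing
\begin{equation}\label{eq:penalized}
\CF(\Omega):=D(\Omega)+\Lambda\varepsilon^2\big||\Omega|-V\big|\quad\text{among }\Omega\subset M_T\text{ with }\tfrac12V\leq|\Omega|\leq2V .
\end{equation}
Minimizers exist when $T<\infty$. Throughout this section, we consider an arbitrary sequence of minimizers $\Omega_i$ with parameters $V_i\to\infty$ and $T_i\in[2R_i,\infty]$. We pass to subsequences freely and omit the index $i$.

Let $x=\lim|\Omega|/V\in[\frac12,2]$. Comparison with the regions in \eqref{eq:competitor} shows that $\limsup2q\,e^{-2qR}\CF(\Omega)\leq Y$. Together with \eqref{eq:expansion}, this gives
\[
Yx^{2/p}+\tfrac2p\Lambda|x-1|\leq Y .
\]
By the choice of $\Lambda$, we have $x=1$. Thus Corollary \ref{cor:expansion} applies and yields a Yamabe minimizer $u$. We now pass to the coordinates adapted to $u$. Then
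\begin{equation}\label{eq:L1}
\mu(N)=1,\qquad S=Y,\qquad\varepsilon^Q\,|\Omega\,\triangle\,M_R|\to0,
\end{equation}
and the obstacle in \eqref{eq:penalized} lies outside of $M_{R+2}$. By minimality,
\begin{equation}\label{eq:minimal}
D(\Omega)\leq D(F)+\Lambda\varepsilon^2|F\,\triangle\,\Omega|\qquad\text{if }F\subset\Omega\cup M_{R+2}\text{ and }|F\,\triangle\,\Omega|\leq\tfrac14V .
\end{equation}
In particular, $P(\Omega)\leq P(F)+(Q+1)|F\,\triangle\,\Omega|$ for such $F$. Since $(M,g)$ has bounded geometry, removing or adding small balls gives the usual density estimates \cite[Chapter 21]{Maggi}. For every small $\sigma>0$ there is $c_\sigma>0$ such that $|\Omega\cap B_{\sigma/2}(x)|\geq c_\sigma$ for all $x$ in the support of $\chi_\Omega$. The same holds for $\Omega^c$ at the points of its support that lie in $M_R$.

\subsection{The height estimate}

\begin{proposition}\label{prop:height}
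Let $\sigma>0$ be small. Then $M_{R-3\sigma}\subset\Omega\subset M_{R+3\sigma}$ for all large $i$.
\end{proposition}

\begin{proof}
We begin with the outer inclusion. For $t\geq R$, let $h(t)=\varepsilon^Q\vol(\Omega,(t,\infty))$. We use $F=\Omega\cap M_t$ in \eqref{eq:minimal}. The part of $\partial^*F$ in $N_t$ has normal $X$, so it does not contribute to \eqref{eq:calibration}. Since $|\div X-Q|\leq C\varepsilon^2$ outside of $M_R$, we obtain
\[
E(\Omega,(t,\infty))\leq C\varepsilon^2\vol(\Omega,(t,\infty)).
\]
We sum the first estimate of Theorem \ref{thm:comparison} (a) over the intervals $(t+k,t+k+2)$, $k=0,1,\ldots$. As $\Psi$ is superadditive, this gives
\begin{equation}\label{eq:iteration}
h(t+\delta)\leq C\delta^{-p}\big(h(t)^{p/2}+\varepsilon^2h(t)\big)\qquad\text{for }0<\delta<1 .
\end{equation}
Suppose that $\Omega\not\subset M_{R+3\sigma}$. By the density estimate, $h(t)\geq c_\sigma\varepsilon^Q$ for $t\leq R+2\sigma$, so that $\varepsilon^2\leq C_\sigma h(t)^{2/Q}$. Since $h\leq1$ and $\frac p2\geq1+\frac2Q$, the estimate \eqref{eq:iteration} becomes
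\[
h(t+\delta)\leq C_\sigma\delta^{-p}h(t)^{1+2/Q}\qquad\text{for }R\leq t<t+\delta\leq R+2\sigma .
\]
By \eqref{eq:L1}, $h(R)\to0$. Stampacchia's lemma \cite[Lemma B.1]{KS} now gives $h(R+\sigma)=0$ for large $i$. This is a contradiction.

For the inner inclusion we use a different vector field. Let $\tilde X=(1-Ae^{-2r})_+X$, where $A$ is a large constant. Where $\tilde X\neq0$,
\[
\div\tilde X=H-Ae^{-2r}\big(H-2X(r)\big)\leq Q+\big(C-\tfrac12A\big)e^{-2r},
\]
because $Q\geq3$. We may therefore fix $A$ so that $\div\tilde X\leq Q-2\Lambda\varepsilon^2$ on $M_R$ for all large $i$. The identity \eqref{eq:calibration} also holds with $\tilde X$ in place of $X$. Let $t\in(R-2,R)$, and let $\alpha(t)$ be the area of $N_t\setminus\Omega$. Using $F=\Omega\cup M_t$ in \eqref{eq:minimal}, we find for almost every such $t$ that
\begin{equation}\label{eq:fill}
\int_{\partial^*\Omega\cap M_t}\big(1-g(\tilde X,\nu)\big)+\Lambda\varepsilon^2|M_t\setminus\Omega|\leq Ae^{-2t}\alpha(t).
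\end{equation}
Outside of $M_{R-3}$ we have $1-g(\tilde X,\nu)\geq\frac12(1-g(X,\nu))$. It follows that $E(\Omega,(R-3,t))\leq C\varepsilon^2\alpha(t)$.

Let $\tilde h(t)=\varepsilon^Q\vol(\Omega^c,(R-3,t))$. Given $R-1\leq t-\delta<t\leq R$, the co-area formula provides $t'\in(t-\frac\delta2,t)$ for which \eqref{eq:fill} holds and $\varepsilon^Q\alpha(t')\leq C\tilde h(t)/\delta$. The second estimate of Theorem \ref{thm:comparison} (a), applied on $(R-3,t')$ with $\frac\delta2$ in place of $\delta$, gives
\[
\tilde h(t-\delta)\leq C\delta^{-3p/2}\big(\tilde h(t)^{p/2}+\varepsilon^2\tilde h(t)\big).
\]
Also, $\tilde h(R)\to0$. If $\vol(\Omega^c,(R-2,R-3\sigma))>0$, then $\tilde h(t)\geq c_\sigma\varepsilon^Q$ for $t\geq R-2\sigma$, and we reach a contradiction as before. Hence $\alpha(t)=0$ for almost every $t\in(R-2,R-3\sigma)$. Now \eqref{eq:fill} shows that $|M_t\setminus\Omega|=0$ for these $t$.
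\end{proof}

By Proposition \ref{prop:height}, $\Omega$ does not touch the obstacle. In the unit charts centered at any sequence of points of $N_R$, the sets $\Omega$ converge to the half-space $\{r<R\}$. They are uniformly almost minimizing by \eqref{eq:minimal}. Hence their boundaries have bounded mean curvature and converge with multiplicity one. By Allard's theorem \cite{Allard}, they converge as graphs in $C^{1,1/2}$. Thus
\begin{equation}\label{eq:graph}
\partial\Omega=\{r=R+f(y)\},\qquad\text{where}\quad\sup_N\big(|f|+\varepsilon|df|_\varepsilon\big)\to0 .
\end{equation}
Here and below, we use the norm $|\xi|_\varepsilon^2:=\big|\xi|_\CH\big|_\gamma^2+\varepsilon^2\big|\xi|_\CT\big|_\gamma^2$ on $T^*N$. Since $\Omega$ minimizes perimeter among nearby sets of the same volume, $\partial\Omega$ has constant mean curvature and is smooth. We write its mean curvature as $Q+\lambda\varepsilon^2$. The first variation of $\CF$ shows that $|\lambda|\leq\Lambda$, with equality if $|\Omega|\neq V$.

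\subsection{The equation for the graph}

Let $J\,dr\,d\mu$ be the volume element of $g$. For $s\in\R$, $y\in N$, and $\xi\in T_y^*N$, we define
\begin{gather*}
\ell(s,y,\xi):=\varepsilon^{Q-2}J\,\big(|dr-\xi|_g-(dr-\xi)(X)\big),\\
k(s,y):=\varepsilon^{Q-2}(H-Q)J,\qquad j(s,y):=\varepsilon^QJ,
\end{gather*}
where the right hand sides are evaluated at $(R+s,y)$. For the region enclosed by the graph of $R+f$, the first term in \eqref{eq:calibration} equals $\varepsilon^{2-Q}\int_N\ell(f,y,df)$. The constant mean curvature equation therefore reads
\begin{equation}\label{eq:EL}
\int_N\ell_\xi\cdot d\phi+(\ell_s+k-\lambda j)\,\phi=0\qquad\text{for all }\phi\in C^{0,1}(N).
\end{equation}

Consider $|dr-\xi|_g-(dr-\xi)(X)$ as a function of $r$ and of the $g_0$-orthonormal components of $\xi$. Near $\xi=0$ it is smooth with bounded derivatives. It vanishes to second order at $\xi=0$, where its Hessian is the identity up to $O(e^{-r})$. Hence, in the range $|s|+\varepsilon|\xi|_\varepsilon=o(1)$ and with respect to the norm $|\cdot|_\varepsilon$,
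\begin{equation}\label{eq:structure}
\begin{gathered}
\ell_\xi(s,y,0)=0,\qquad\ell_{\xi\xi}=\operatorname{id}+o(1),\\
|\ell_{s\xi}|\leq C|\xi|_\varepsilon,\qquad|\ell_s|+|\ell_{ss}|\leq C|\xi|_\varepsilon^2 .
\end{gathered}
\end{equation}
By Definition \ref{def:admissible} and \eqref{eq:L1},
\begin{equation}\label{eq:kj}
|k-Ye^{(Q-2)s}|+|j-e^{Qs}|\leq C\varepsilon,
\end{equation}
and the same bound holds for the derivatives of these differences with respect to $s$.

\begin{proof}[Proof of Theorem \ref{thm:graphs}]
Taking $\phi=f$ in \eqref{eq:EL} and using \eqref{eq:graph} and \eqref{eq:structure}, we see that $\int_N|df|_\varepsilon^2\to0$. Taking $\phi=1$, we then obtain $\lambda\to Y$. In particular $|\lambda|<\Lambda$, so that $|\Omega|=V$.

We return to the original coordinates. The sequence of minimizers was arbitrary. Hence there is $V_0>0$ such that, for all $V\geq V_0$ and all $T\in[2R,\infty]$, every minimizer of \eqref{eq:penalized} has volume $V$, lies in $M_{2R}$, and is enclosed by a smooth graph. It follows that the minimum is the same for all finite $T$.

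Every set of finite volume and finite perimeter can be approximated in perimeter by bounded sets of the same volume: one cuts it off along a suitable slice $N_t$ and restores the lost volume with a small ball. Thus the minimizers for finite $T$ are also minimizers for $T=\infty$. Since they have volume $V$, they are isoperimetric regions. Conversely, every isoperimetric region of volume $V$ has the same value of $\CF$, and is therefore a minimizer for $T=\infty$. So the preceding analysis applies to every sequence of isoperimetric regions with $V_i\to\infty$. The remaining assertions follow from \eqref{eq:graph} and $\lambda\to Y$.
\end{proof}

\section{Uniqueness and the isoperimetric foliation}\label{sec:uniqueness}

In this section, $(M,g)$ is admissible and subcritical, and its Yamabe minimizer is unique and non-degenerate. We work in the coordinates adapted to this minimizer. By Section \ref{sec:graphs}, every isoperimetric region of large volume $V$ is described by a solution $(f,\lambda)$ of \eqref{eq:EL} that satisfies \eqref{eq:graph} and $\lambda\to Y$ as $V\to\infty$.

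\subsection{A gradient estimate}

So far we only know that $|df|_\varepsilon=o(\varepsilon^{-1})$. This is not enough to bound the coefficients of the linearized equation.

\begin{proposition}\label{prop:gradient}
For all large $V$, we have
\[
\sup_N|f|+|\lambda-Y|+\Big(\int_N|df|_\varepsilon^2\Big)^{1/2}\leq C\varepsilon\qquad\text{and}\qquad\sup_N|df|_\varepsilon\leq C .
\]
\end{proposition}

\begin{proof}
Let $\bar f=\int_Nf$. Since $Q\varepsilon^QV=1$, we have $|\int_Ne^{Qf}-1|\leq C\varepsilon$. Hence $|\bar f|\leq o(1)\|f\|_2+C\varepsilon$. By \eqref{eq:kj},
\begin{equation}\label{eq:source}
\big|k-\lambda j-(Y-\lambda)+2Yf\big|\leq o(1)|f|+C\varepsilon .
\end{equation}
We take $\phi=f-\bar f$ in \eqref{eq:EL}. Using \eqref{eq:structure}, we find
\[
(1-o(1))\int_N|df|_\varepsilon^2-2Y\int_N(f-\bar f)^2\leq o(1)\|f\|_2^2+C\varepsilon\|f\|_2 .
\]
By \eqref{eq:nondegenerate} and (F1), the left hand side is at least a positive multiple of $\int_N|df|_\varepsilon^2+(f-\bar f)^2$. Therefore $\int_N|df|_\varepsilon^2+f^2\leq C\varepsilon^2$. The choice $\phi=1$ now gives $|\lambda-Y|\leq C\varepsilon$.

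Let $z=|f|+\varepsilon$. By \eqref{eq:source}, $|k-\lambda j|\leq Cz$. For $a\geq2$ we take $\phi=z^{a-2}f$ in \eqref{eq:EL}. The term with $\ell_s$ can be absorbed because $\sup|f|\to0$. We obtain
\[
\int_Nz^{a-2}|\nabla_\CH z|^2\leq C\int_Nz^a,
\]
with $C$ independent of $a$. By (F1), $\|z\|_{ap/2}\leq(Ca^2)^{1/a}\|z\|_a$. Iterating, we find that $\sup z\leq C\|z\|_2\leq C\varepsilon$.

Finally, we pass to the unit charts, where $f$ is bounded in $C^{1,1/2}$. The graph of $R+f$ and the slice $N_R$ both have mean curvature within $C\varepsilon^2$ of $Q$. We subtract their equations. This shows that $f$ solves a uniformly elliptic linear equation in divergence form, with H\"older continuous coefficients and a right hand side bounded by $C\varepsilon^2$. The interior estimate \cite[Theorem 8.32]{GT} gives $\varepsilon|df|_\varepsilon\leq C(\sup|f|+\varepsilon^2)\leq C\varepsilon$.
\end{proof}

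\subsection{The uniqueness argument}

\begin{proposition}\label{prop:difference}
There are $V_0,\delta>0$ with the following properties. Let $\{r=\rho\}$ bound an isoperimetric region of volume $V\geq V_0$, and let $\varepsilon=e^{-R(V)}$.
\begin{enumerate}[(a)]
\item Let $\{r=\rho+z\}$ bound an isoperimetric region of volume $V+\varepsilon^{-Q}\tau$, where $|\tau|\leq\delta$. Then $\sup_N|z-\tau|\leq\frac12|\tau|$.
\item Let $z\in C^{2}(N)$ be such that the derivative at $t=0$ of the mean curvature of $\{r=\rho+tz\}$ is constant on $N$. Let $\varepsilon^{-Q}\tau$ be the derivative of the enclosed volume. Then $\sup_N|z-\tau|\leq\frac12|\tau|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that there is a sequence of counterexamples with $V\to\infty$ and, in case (a), $\tau\to0$. Then $z\neq0$. In case (a), we write \eqref{eq:EL} for both graphs, with the same $R=R(V)$, and subtract. In case (b), we differentiate \eqref{eq:EL}. In either case there is a constant $\kappa$, the difference or the derivative of $\lambda$, such that
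\begin{equation}\label{eq:linear}
\int_N(a\,dz+bz)\cdot d\phi+(b\cdot dz+cz-\kappa j_1)\,\phi=0\quad\text{for all }\phi,\qquad\int_Nj_2z=\tau .
\end{equation}
The coefficients $a$, $b$, $c$ are the averages of $\ell_{\xi\xi}$, $\ell_{s\xi}$, and $\ell_{ss}+k_s-\lambda j_s$ along the segment that joins the two solutions in case (a), and their values at $f$ in case (b). By \eqref{eq:structure} and \eqref{eq:kj}, we have $a=\operatorname{id}+o(1)$ and $j_1,j_2\to1$ uniformly. By Proposition \ref{prop:gradient}, $b$ and $c$ are uniformly bounded, and $|b|\to0$ and $c\to-2Y$ in $L^s$ for every $s<\infty$.

The system \eqref{eq:linear} and the asserted inequality are homogeneous in $(z,\kappa,\tau)$. We rescale so that $\|z\|_2+|\kappa|=1$. The choice $\phi=z$ shows that $\int_N|dz|_\varepsilon^2\leq C$. Along a subsequence, $\kappa\to\kappa_\infty$, and $z\to z_\infty$ weakly in $W^{1,2}$ and strongly in $L^2$. For fixed smooth $\phi$, the contribution of $\CT$ to \eqref{eq:linear} tends to zero. Hence
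\[
-\Delta_\CH z_\infty-2Yz_\infty=\kappa_\infty .
\]
We test this equation with $z_\infty-\int_Nz_\infty$. By \eqref{eq:nondegenerate}, $z_\infty$ is constant. Then $\kappa_\infty=-2Yz_\infty$, and the normalization shows that $z_\infty\neq0$. Moreover, $\tau\to z_\infty$.

The function $z-z_\infty$ solves a linear equation with the bounded coefficients $a$, $b$, $c$. Its inhomogeneous terms $bz_\infty$ and $cz_\infty-\kappa j_1$ tend to zero in $L^{2Q}$. Moser's iteration \cite[Theorem 8.15]{GT} uses only the Sobolev inequality, which by (F1) holds for $|\cdot|_\varepsilon$ with dimension $Q$ and with a constant independent of $\varepsilon$. It gives
\[
\sup_N|z-z_\infty|\leq C\big(\|z-z_\infty\|_2+\|bz_\infty\|_{2Q}+\|cz_\infty-\kappa j_1\|_{2Q}\big)\to0 .
\]
Thus $z/\tau\to1$ uniformly, a contradiction.
\end{proof}

\subsection{Existence of the foliation}

\begin{theorem}\label{thm:foliation}
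Let $(M,g)$ be admissible and subcritical, with a unique and non-degenerate Yamabe minimizer. There is $V_0>0$ such that there is exactly one isoperimetric region $\Omega_V$ of each volume $V\geq V_0$. The hypersurfaces $\partial\Omega_V$ are strictly volume preserving stable and form a smooth foliation of $M\setminus\Omega_{V_0}$.
\end{theorem}

\begin{proof}
Uniqueness is the case $\tau=0$ of Proposition \ref{prop:difference} (a). Write $\partial\Omega_V=\{r=\rho_V\}$. The same statement shows that $V\mapsto\rho_V$ is continuous in $C^0(N)$. By elliptic estimates, it is continuous in $C^{2,1/2}(N)$.

Consider the map $C^{2,1/2}(N)\times\R\to C^{0,1/2}(N)\times\R$ that sends $(\rho,h)$ to the mean curvature of $\{r=\rho\}$ minus $h$, and to the enclosed volume. Its derivative at $\rho_V$ is a Fredholm operator of index zero. It is injective by the case $\tau=0$ of Proposition \ref{prop:difference} (b). The inverse function theorem shows that $\rho_V$ depends smoothly on $V$. Applying (b) to $z=\partial_V\rho_V$ gives $\partial_V\rho_V\geq\frac12\varepsilon^Q>0$. Since $\min\rho_V\to\infty$, the graphs foliate $M\setminus\Omega_{V_0}$.

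Finally, the second variation of area under volume preserving deformations is non-negative because $\Omega_V$ is isoperimetric. Its kernel is trivial by (b).
\end{proof}

\begin{remark}\label{rem:examples}
Let $(M,g)$ be subcritical with $Y\leq0$. In the coordinates adapted to a minimizer, H\"older's inequality gives
\[
\CE(v)=\tfrac1q\|\nabla_\CH v\|_2^2+Y\|v\|_2^2\geq Y\|v\|_p^2 .
\]
For $v\geq0$, equality holds only if $v$ is constant. Thus the minimizer is unique, and \eqref{eq:nondegenerate} is clear. If $Y>0$ in case (a) of Theorem \ref{thm:main} and the conformal infinity contains an Einstein metric, then uniqueness and non-degeneracy follow from M. Obata's theorem \cite{Obata} and the Lichnerowicz--Obata eigenvalue estimate.

On the other hand, let $M$ be the quotient of $\Hyp^{n+1}$ by a translation of length $l$ along a geodesic. Then $N=(\R/l\mathbb Z)\times\Sph^{n-1}$. The Yamabe quotient of a function that is invariant under the circle action is at least $c_nl^{2/n}$ with $c_n>0$. Since $Y\leq Y_*$, no minimizer is invariant when $l$ is large; cf. \cite{Schoen}. By \eqref{eq:convergence}, large isoperimetric regions are then not invariant either. They come in continuous families.
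\end{remark}

\section{The sharp isoperimetric inequality}\label{sec:sharp}

Let $\omega_n$ be the area of $\Sph^n$. In our normalization, $Y(\Sph^n)=\frac n2\omega_n^{2/n}$. Poincar\'e--Einstein manifolds are admissible by \eqref{eq:FG} below. The proof of \eqref{eq:sharp} applies to every admissible manifold with $\CT=0$, $Y>0$, and $\Ric\geq-ng$.

We use the following form of the differential inequality of C. Bavard and P. Pansu \cite{BP}, proven in \cite[Theorem 1.1]{APPS}. Let $(M,g)$ be a complete non-compact manifold of dimension $n+1$ with $\Ric\geq-ng$ whose unit balls have volume bounded away from zero. Then $A_g$ is positive and continuous, and $\psi=A_g^{(n+1)/n}$ satisfies
\begin{equation}\label{eq:BP}
\psi''\leq(n+1)\,\psi^{\frac{1-n}{n+1}}
\end{equation}
on $(0,\infty)$ in the viscosity sense, and hence in the sense of distributions. In particular, $\psi$ is locally semi-concave. Below, derivatives are taken from the left.

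\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Consider the function
\[
W:=A_g^{2/n}\big((A_g')^2-n^2\big)=\big(\tfrac n{n+1}\big)^2(\psi')^2-n^2\psi^{\frac2{n+1}} .
\]
By \eqref{eq:BP}, $W$ is non-increasing on every interval on which $\psi'>0$. By Corollary \ref{cor:expansion},
\[
\limsup_{V\to\infty}\,(nV)^{2/n}\big(A_g'(V)-n\big)\geq Y,
\]
for otherwise integration would contradict \eqref{eq:expansion}. So there are $V_k\to\infty$ with $A_g'(V_k)>n$ and $\liminf W(V_k)\geq2nY$.

Let $(V_*,V_k]$ be the largest interval of this form on which $\psi'>0$. There, $W\geq W(V_k)>0$, and hence $A_g'>n$. If $V_*>0$, then semi-concavity gives $A_g'(V_*)\geq n$. As the left derivative is continuous from the left, the interval could then be extended. Thus $V_*=0$. Letting $k\to\infty$, we conclude that
\[
A_g'>0\qquad\text{and}\qquad W\geq2nY=n^2(\theta\omega_n)^{2/n}\qquad\text{on }(0,\infty).
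\]
Define $s(V)>0$ by $A_g(V)=\theta\omega_n\sinh^ns(V)$. The last inequality says that $A_g'\geq n\coth s$, or, equivalently, that $s'\,\theta\omega_n\sinh^ns\geq1$. Integrating, we find
\[
\omega_n\int_0^{s(V)}\sinh^nt\,dt\geq\frac V\theta .
\]
The left hand side is the volume of a ball in $\Hyp^{n+1}$ with boundary area $A_g(V)/\theta$. This proves \eqref{eq:sharp}.

Applying \eqref{eq:expansion} to $\Hyp^{n+1}$, we obtain for every $\theta'>0$ that
\[
\theta'A_\Hyp(V/\theta')=nV+\frac{(\theta')^{2/n}Y(\Sph^n)+o(1)}{n-2}(nV)^{\frac{n-2}n}.
\]
If $\theta'>\theta$, this exceeds $A_g(V)$ for large $V$.

Finally, let $n=3$. Let $r$ be the coordinate in \eqref{eq:FG} that belongs to a Yamabe metric of unit volume. The renormalized volume $V_{\rm ren}$ is the constant term in the expansions \cite{Graham2}
\[
|M_t|=\tfrac13e^{3t}+ce^t+V_{\rm ren}+o(1),\qquad P(M_t)=e^{3t}+ce^t+o(1).
\]
By \eqref{eq:competitor}, $-2c=Y$. With $V=|M_t|$, this gives
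\[
P(M_t)=3V+Y(3V)^{1/3}-3V_{\rm ren}+o(1).
\]
The same formula holds for the balls of $\Hyp^4$, whose renormalized volume is $\frac{4\pi^2}3$. Therefore
\[
\theta A_\Hyp(V/\theta)=3V+Y(3V)^{1/3}-4\pi^2\theta+o(1),
\]
and \eqref{eq:sharp} shows that $V_{\rm ren}\leq\frac{4\pi^2}3\theta$.
\end{proof}

\appendix

\section{The geometry of Poincar\'e--Einstein manifolds}\label{sec:PE}

A Poincar\'e--Einstein manifold is the interior $M$ of a compact connected manifold of dimension $n+1$ with boundary $N$, with a metric $g$ such that $\Ric=-ng$. We require that, for a defining function $x$ of $N$, the metric $x^2g$ extends to a $C^2$ metric on $M\cup N$ that induces a smooth conformal class on $N$. Let $n\geq3$, and let $\gamma$ be a smooth metric in this class. By \cite{CDLS,Graham2}, there is a collar in which
\begin{equation}\label{eq:FG}
g=dr^2+e^{2r}\gamma_r,\qquad\gamma_r=\gamma-e^{-2r}\mathsf P_\gamma+\ldots .
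\end{equation}
Here, $\mathsf P_\gamma$ is the Schouten tensor, and the components of the remainder in a fixed frame on $N$ are $O(e^{-3r})$. The mean curvature of the slices is
\[
H=n+\tfrac12\tr_{\gamma_r}\partial_r\gamma_r=n+e^{-2r}\tr_\gamma\mathsf P_\gamma+O(e^{-3r}).
\]
Thus $(M,g)$ is admissible with $\CT=0$, $Q=n$, and $S=\frac{1}{2(n-1)}\Scal_\gamma$. The energy $\CE$ is the usual Yamabe energy divided by $2(n-1)$.

\begin{proposition}\label{prop:PE}
A Poincar\'e--Einstein manifold of dimension $n+1\geq4$ is subcritical unless it is hyperbolic space.
\end{proposition}

\begin{proof}
If $N$ is disconnected, then all of its components have negative Yamabe constant by \cite{WY,CG}. Suppose that $N$ is connected and $Y=Y_*$. By T. Aubin's sharp Sobolev inequality, $Y_*=Y(\Sph^n)$; see \cite{LP}. Thus $\theta=1$ in Theorem \ref{thm:sharp}. The volume $v(s)$ of a geodesic ball of radius $s$ then satisfies $v'\geq A_\Hyp(v)$ almost everywhere. It is therefore at least the volume of a hyperbolic ball of the same radius. By the equality case of the Bishop--Gromov theorem, $(M,g)$ is $\Hyp^{n+1}$; cf. \cite{DJ,LQS}.
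\end{proof}

\section{The geometry of strictly pseudoconvex domains}\label{sec:domains}

Let $M\subset\C^m$, $m\geq2$, be a bounded strictly pseudoconvex domain with smooth boundary $N$. Then $N$ is connected. We associate with a potential $\Phi$ the metric $|v|^2=\Phi_{j\bar k}v^j\bar v^k$, and we normalize the K\"ahler--Einstein and Bergman metrics so that their holomorphic sectional curvature tends to $-4$ at $N$.

Let $\varphi$ be C. Fefferman's smooth defining function \cite{Fefferman2}. It is positive in $M$ and satisfies
\[
\mathcal J[\varphi]:=(-1)^m\det\begin{pmatrix}\varphi&\varphi_{\bar k}\\ \varphi_j&\varphi_{j\bar k}\end{pmatrix}=1+O(\varphi^{m+1}).
\]
Both metrics have a potential $-\log\varphi+w$, where $w$ and its iterated derivatives along vector fields tangent to $N$ are bounded by multiples of $\varphi^2$. For the K\"ahler--Einstein metric of S.-Y. Cheng and S.-T. Yau \cite{CY}, this follows from the expansion of J. Lee and R. Melrose \cite{LM}. For the Bergman metric, it follows from the expansion of the Bergman kernel \cite{Fefferman1,Graham1}.

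\begin{proposition}\label{prop:domains}
With either metric, $M$ is admissible with $Q=2m$, and $\CE$ is a constant multiple of the CR Yamabe energy of $N$. If $M$ is not biholomorphic to the ball, then it is subcritical.
\end{proposition}

\begin{proof}
Let $\varphi=e^{-2r}$ and $\vartheta=\operatorname{Im}\partial\varphi$. Let $B$ be the quadratic form $-\varphi_{j\bar k}v^j\bar v^k$. Near $N$, the metric with potential $-\log\varphi$ is
\[
g_\varphi=dr^2+e^{2r}B+e^{4r}\vartheta^2 .
\]
Let $\vartheta_0$ be the restriction of $\vartheta$ to $TN$, let $\CH=\ker\vartheta_0$, and let $\CT$ be spanned by the Reeb field. We set $\gamma=B|_\CH+\vartheta_0^2$. Choose a smooth collar with coordinates $(\varphi,y)$ such that $\vartheta(\partial_\varphi)=0$ along $N$. Then $e^{2r}(\vartheta-\vartheta_0)=O(e^{-r})$ and $e^{2r}(B-\gamma|_\CH)=O(e^{-r})$. Hence $g_\varphi=g_0+O(e^{-r})$.

Let $\xi$ be the $(1,0)$-vector field with $\partial\varphi(\xi)=1$ that is $B$-orthogonal to $\ker\partial\varphi$, and let $\kappa=-\varphi_{j\bar k}\xi^j\bar\xi^k$; cf. \cite{GL}. Both are smooth up to $N$. Since $2r$ is a potential for $g_\varphi$, we have $\Delta r=2m$. Evaluating $g_\varphi$ on $\xi$ gives $|\nabla r|^{-2}=1+\kappa\varphi$. Therefore
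\[
H=\div\big(\sqrt{1+\kappa\varphi}\;\nabla r\big)=2m+(m-1)\,\kappa|_N\,e^{-2r}+O(e^{-3r}).
\]
The correction $w$ changes the metric and $H$ by $O(e^{-4r})$. Thus both metrics are admissible, with $S=(m-1)\kappa|_N$.

Since $\mathcal J[\varphi]=1+O(\varphi^2)$, the formula of S.-Y. Li and H.-S. Luk \cite{LL} shows that the contact form with Levi form $B|_\CH$ has Webster scalar curvature $\Scal_W=m(m-1)\kappa|_N$. In a unitary frame for this Levi form, $|\nabla_\CH u|^2=4\sum_\alpha|u_\alpha|^2$. Hence
\[
m\,\CE(u)=\int_N\Big(2+\frac2{m-1}\Big)\,2\sum_\alpha|u_\alpha|^2+\Scal_Wu^2 .
\]
This is the CR Yamabe energy of D. Jerison and J. Lee \cite{JL1}, up to the dimensional constant that relates $\mu$ to the contact volume form.

Let $Y_{\rm ball}$ be the value of $Y$ for the unit ball. It is the sharp Sobolev constant of the Heisenberg group \cite{JL1}. By Darboux's theorem, near each point of $N$ we may identify $\CH$ and $\mu$ with the horizontal distribution and the measure of the Heisenberg group, in such a way that the horizontal metrics agree at that point. A partition of unity then gives \eqref{eq:aubin} for every $A<Y_{\rm ball}$. Thus $Y_*\geq Y_{\rm ball}$.

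It remains to quote the strict inequality $Y<Y_{\rm ball}$, which holds unless $N$ is CR equivalent to the standard sphere. For $m\geq3$ and $N$ not locally spherical, it is due to D. Jerison and J. Lee \cite{JL2}. For locally spherical $N$, it is due to J.-H. Cheng, H.-L. Chiu, and P. Yang \cite{CCY} when $m\geq4$. When $m=3$, it is due to J.-H. Cheng and H.-L. Chiu \cite{CC} for spin manifolds, and $N$ is spin because it is a two-sided hypersurface of $\C^3$. For $m=2$, it follows from the work of J.-H. Cheng, A. Malchiodi, and P. Yang \cite{CMY}, together with Y. Takeuchi's theorem \cite{Takeuchi} that the CR Paneitz operator of an embeddable CR manifold is non-negative. Finally, a CR equivalence of $N$ with the sphere extends to a biholomorphism of $M$ with the ball, by the Bochner--Hartogs theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Allard} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. \textbf{95} (1972).

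\bibitem{AFP} L. Ambrosio, N. Fusco, and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{APPS} G. Antonelli, E. Pasqualetto, M. Pozzetta, and D. Semola, \emph{Sharp isoperimetric comparison on non-collapsed spaces with lower Ricci bounds}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{58} (2025).

\bibitem{APPS2} G. Antonelli, E. Pasqualetto, M. Pozzetta, and D. Semola, \emph{Asymptotic isoperimetry on non collapsed spaces with lower Ricci bounds}, Math. Ann. \textbf{389} (2024).

\bibitem{BP} C. Bavard and P. Pansu, \emph{Sur le volume minimal de $\R^2$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{19} (1986).

\bibitem{Bray} H. Bray, \emph{The Penrose inequality in general relativity and volume comparison theorems involving scalar curvature}, Ph.D. thesis, Stanford University, 1997.

\bibitem{Brendle} S. Brendle, \emph{Sobolev inequalities in manifolds with nonnegative curvature}, Comm. Pure Appl. Math. \textbf{76} (2023).

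\bibitem{CG} M. Cai and G. Galloway, \emph{Boundaries of zero scalar curvature in the AdS/CFT correspondence}, Adv. Theor. Math. Phys. \textbf{3} (1999).

\bibitem{CC} J.-H. Cheng and H.-L. Chiu, \emph{Positive mass theorem and the CR Yamabe equation on 5-dimensional contact spin manifolds}, Adv. Math. \textbf{404} (2022).

\bibitem{CCY} J.-H. Cheng, H.-L. Chiu, and P. Yang, \emph{Uniformization of spherical CR manifolds}, Adv. Math. \textbf{255} (2014).

\bibitem{CMY} J.-H. Cheng, A. Malchiodi, and P. Yang, \emph{A positive mass theorem in three dimensional Cauchy--Riemann geometry}, Adv. Math. \textbf{308} (2017).

\bibitem{CY} S.-Y. Cheng and S.-T. Yau, \emph{On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. \textbf{33} (1980).

\bibitem{Chodosh} O. Chodosh, \emph{Large isoperimetric regions in asymptotically hyperbolic manifolds}, Comm. Math. Phys. \textbf{343} (2016).

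\bibitem{CESY} O. Chodosh, M. Eichmair, Y. Shi, and H. Yu, \emph{Isoperimetry, scalar curvature, and mass in asymptotically flat Riemannian 3-manifolds}, Comm. Pure Appl. Math. \textbf{74} (2021).

\bibitem{CESZ} O. Chodosh, M. Eichmair, Y. Shi, and J. Zhu, \emph{Characterization of large isoperimetric regions in asymptotically hyperbolic initial data}, Comm. Math. Phys. \textbf{368} (2019).

\bibitem{CEV} O. Chodosh, M. Eichmair, and A. Volkmann, \emph{Isoperimetric structure of asymptotically conical manifolds}, J. Differential Geom. \textbf{105} (2017).

\bibitem{CDLS} P. Chru\'sciel, E. Delay, J. Lee, and D. Skinner, \emph{Boundary regularity of conformally compact Einstein metrics}, J. Differential Geom. \textbf{69} (2005).

\bibitem{DJ} S. Dutta and M. Javaheri, \emph{Rigidity of conformally compact manifolds with the round sphere as the conformal infinity}, Adv. Math. \textbf{224} (2010).

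\bibitem{EM} M. Eichmair and J. Metzger, \emph{Unique isoperimetric foliations of asymptotically flat manifolds in all dimensions}, Invent. Math. \textbf{194} (2013).

\bibitem{Fefferman1} C. Fefferman, \emph{The Bergman kernel and biholomorphic mappings of pseudoconvex domains}, Invent. Math. \textbf{26} (1974).

\bibitem{Fefferman2} C. Fefferman, \emph{Monge--Amp\`ere equations, the Bergman kernel, and geometry of pseudoconvex domains}, Ann. of Math. \textbf{103} (1976).

\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{Graham1} C. R. Graham, \emph{Scalar boundary invariants and the Bergman kernel}, Complex analysis II, Lecture Notes in Math. 1276, Springer, 1987.

\bibitem{Graham2} C. R. Graham, \emph{Volume and area renormalizations for conformally compact Einstein metrics}, Rend. Circ. Mat. Palermo (2) Suppl. \textbf{63} (2000).

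\bibitem{GL} C. R. Graham and J. Lee, \emph{Smooth solutions of degenerate Laplacians on strictly pseudoconvex domains}, Duke Math. J. \textbf{57} (1988).

\bibitem{HMR} O. Hijazi, S. Montiel, and S. Raulot, \emph{The Cheeger constant of an asymptotically locally hyperbolic manifold and the Yamabe type of its conformal infinity}, Comm. Math. Phys. \textbf{374} (2020).

\bibitem{HY} G. Huisken and S.-T. Yau, \emph{Definition of center of mass for isolated physical systems and unique foliations by stable spheres with constant mean curvature}, Invent. Math. \textbf{124} (1996).

\bibitem{JL1} D. Jerison and J. Lee, \emph{The Yamabe problem on CR manifolds}, J. Differential Geom. \textbf{25} (1987).

\bibitem{JL2} D. Jerison and J. Lee, \emph{Intrinsic CR normal coordinates and the CR Yamabe problem}, J. Differential Geom. \textbf{29} (1989).

\bibitem{Kalaj} D. Kalaj, \emph{The Gromov--Ros conjecture for rank-one symmetric spaces of noncompact type}, arXiv:2607.20055.

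\bibitem{KS} D. Kinderlehrer and G. Stampacchia, \emph{An introduction to variational inequalities and their applications}, SIAM, 2000.

\bibitem{LM} J. Lee and R. Melrose, \emph{Boundary behaviour of the complex Monge--Amp\`ere equation}, Acta Math. \textbf{148} (1982).

\bibitem{LP} J. Lee and T. Parker, \emph{The Yamabe problem}, Bull. Amer. Math. Soc. \textbf{17} (1987).

\bibitem{LQS} G. Li, J. Qing, and Y. Shi, \emph{Gap phenomena and curvature estimates for conformally compact Einstein manifolds}, Trans. Amer. Math. Soc. \textbf{369} (2017).

\bibitem{LL} S.-Y. Li and H.-S. Luk, \emph{An explicit formula for the Webster pseudo-Ricci curvature on real hypersurfaces and its application for characterizing balls in $\C^n$}, Comm. Anal. Geom. \textbf{14} (2006).

\bibitem{Lions} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The limit case, part 1}, Rev. Mat. Iberoam. \textbf{1} (1985).

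\bibitem{Maggi} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

\bibitem{MP} R. Mazzeo and F. Pacard, \emph{Constant curvature foliations in asymptotically hyperbolic spaces}, Rev. Mat. Iberoam. \textbf{27} (2011).

\bibitem{NSW} A. Nagel, E. Stein, and S. Wainger, \emph{Balls and metrics defined by vector fields I: Basic properties}, Acta Math. \textbf{155} (1985).

\bibitem{Obata} M. Obata, \emph{The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. \textbf{6} (1971).

\bibitem{RS} L. Rothschild and E. Stein, \emph{Hypoelliptic differential operators and nilpotent groups}, Acta Math. \textbf{137} (1976).

\bibitem{SC} A. S\'anchez-Calle, \emph{Fundamental solutions and geometry of the sum of squares of vector fields}, Invent. Math. \textbf{78} (1984).

\bibitem{Schoen} R. Schoen, \emph{Variational theory for the total scalar curvature functional for Riemannian metrics and related topics}, Lecture Notes in Math. 1365, Springer, 1989.

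\bibitem{SW} N. Seiberg and E. Witten, \emph{The D1/D5 system and singular CFT}, J. High Energy Phys. (1999), no. 4, 017.

\bibitem{Takeuchi} Y. Takeuchi, \emph{Nonnegativity of the CR Paneitz operator for embeddable CR manifolds}, Duke Math. J. \textbf{169} (2020).

\bibitem{VV} F. Vargas Pallete and C. Viana, \emph{Isoperimetric interpretation for the renormalized volume of convex co-compact hyperbolic 3-manifolds}, arXiv preprint, 2021.

\bibitem{WW} X. Wang and Z. Wang, \emph{On a sharp inequality relating Yamabe invariants on a Poincar\'e--Einstein manifold}, Proc. Amer. Math. Soc. \textbf{150} (2022).

\bibitem{WY} E. Witten and S.-T. Yau, \emph{Connectedness of the boundary in the AdS/CFT correspondence}, Adv. Theor. Math. Phys. \textbf{3} (1999).

\end{thebibliography}

\end{document}
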